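\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\End}{\operatorname{End}}
\newcommand{\hH}{\widehat{H}}

\title[A short proof of the Prime Graph Question]{A short answer to the Prime Graph Question for Conway simple groups, and for all finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Margolis answered the Prime Graph Question for the integral group rings of the three Conway simple groups by means of Brauer trees, Littlewood--Richardson coefficients and computer calculations. We give a short proof which relies on textbook group cohomology instead. It uses no property of the Conway groups, and so it answers the question for every finite group. The eigenvalue inequality behind the original proof follows from the same argument.
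\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and let $\V(\Z G)$ be the group of units of augmentation $1$ in $\Z G$. Zassenhaus conjectured that every torsion element of $\V(\Z G)$ is conjugate in $\Q G$ to an element of $G$. This is false \cite{EM18}, but one may still ask how much the orders of torsion units resemble the orders of group elements. By a theorem of Cohn and Livingstone \cite{CL} the same prime powers occur as orders in $\V(\Z G)$ and in $G$. Kimmerle \cite{Kim} asked about the next case.

\medskip
\noindent\textbf{Prime Graph Question:} Suppose that $\V(\Z G)$ has an element of order $pq$, where $p\neq q$ are primes. Must $G$ have one too?
\medskip

Kimmerle and Konovalov reduced the question to almost simple groups \cite{KK}, and these have been studied family by family. For the Conway groups, the computations of Bovdi, Konovalov and Linton \cite{BKL} left open the order $35$ for $Co_3$ and $Co_2$ and the orders $55$ and $65$ for $Co_1$. Margolis \cite{Mar} excluded these orders by further computations and an inequality for Brauer trees, which he proved with Young tableaux. His method was extended in \cite{BM, CM, EM22}. In particular, Caicedo and Margolis \cite{CM} answered the question whenever $p$ divides $|G|$ exactly once. This covers the Conway groups without a computer, and it is the simplest earlier proof known to us. It needs the theory of blocks of cyclic defect and an induction over the Brauer tree with Littlewood--Richardson tableaux. To our knowledge the general question has remained open, cf.\ \cite{Ver}.

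We prove the following without blocks, tableaux, character tables or the reduction theorem.

\begin{theorem}\label{ThPQ}
The Prime Graph Question has a positive answer for every finite group. In particular it has a positive answer for $Co_3$, $Co_2$ and $Co_1$.
\end{theorem}

Our tool is a statement about the group ring over the $p$-adic integers $\Z_p$. For an element $a$ of a group ring of $G$, write $\eps(a)$ for the sum of all its coefficients. Write $\eps_g(a)$ for the sum of its coefficients on the conjugacy class of $g$, the \emph{partial augmentation} at $g$. An element of finite order is \emph{$p$-singular} if $p$ divides its order and \emph{$p$-regular} otherwise.

\begin{theorem}\label{ThSplit}
Let $u$ be a unit of $\Z_pG$ of order $pm$, where $p\nmid m$. There is an idempotent $e\in\Z_pG$ commuting with $u$ such that, for every $p$-singular $t\in\langle u\rangle$ and every $g\in G$,
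\[
\eps_g(te)=0\quad\text{if $g$ is $p$-regular},\qquad
\eps_g(t(1-e))=0\quad\text{if $g$ is $p$-singular}.
\]
\end{theorem}

Theorem~\ref{ThPQ} follows by taking augmentations. Theorem~\ref{ThSplit} also gives the inequality of \cite[Theorem 1.2]{Mar}, which we state in rearranged form. It is not needed for Theorem~\ref{ThPQ}. Here $\mu(\eta,u,\chi)$ is the multiplicity of the eigenvalue $\eta$ of $u$ in a representation with character $\chi$.

\begin{theorem}[Margolis]\label{ThIneq}
Let $p$ be an odd prime. Suppose that $\chi_1,\dots,\chi_p$ are the ordinary irreducible characters of a $p$-block of $G$ whose Brauer tree is a line with these vertices in this order, and that $p$ is unramified in their rings of values. Let $u\in\V(\Z G)$ have order $pm$ with $p\nmid m$, let $\xi^m=1$, and let $\zeta$ be a primitive $p$-th root of unity. Then
\[
\mu(\xi,u,\chi_1)+\sum_{i=1}^{p}(-1)^{i-1}\mu(\xi\zeta,u,\chi_i)\geq 0 .
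\]
\end{theorem}

The ingredients of the proof have a long history. Viewing a group ring as a module for $G\times\langle u\rangle$ is the usual double action formalism, see \cite[Section 38]{Seh} and \cite{EM18}. Splitting a module by means of cohomology classes is the idea of Carlson's connectedness theorem \cite{Car}, and Proposition~\ref{PropSplit} is a lattice version of a special case, proved directly. We were led to it by Benson's work on modules without cohomology \cite{Ben}. Lemma~\ref{LemClass} is a standard use of Chern classes, in the spirit of Venkov \cite{Ven} and Swan \cite{Swa}. We also recall that Roggenkamp and Scott considered cohomology varieties in connection with $p$-subgroups of units. What we add is the application of the splitting to partial augmentations.

Section 2 collects the standard facts we use, Section 3 constructs the idempotent, and Section 4 deduces the three theorems.

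\section{Preliminaries and methods}

We write $x_p$ for the $p$-part of an element $x$ of finite order. We use two facts about a $\Z_pH$-lattice, $H$ a finite group \cite[\S\S18, 19]{CR}. It is projective if its restriction to a Sylow $p$-subgroup is projective. If it is projective, its character vanishes on $p$-singular elements.

\subsection{The double action}\label{SecDouble}

Let $U$ be a finite cyclic group of units of $\Z_pG$. Then $X=\Z_pG$ is a lattice for $G\times U$ under $(g,t)\cdot x=gxt$. Its endomorphisms are the right multiplications by the elements of $\Z_pG$ which commute with $U$.

\begin{lemma}\label{LemTrace}
Let $e\in\Z_pG$ be an idempotent commuting with $U$. Let $g\in G$, $t\in U$ and $D=\langle(g_p^{-1},t_p)\rangle$. If $D\neq1$ and $Xe$ is projective over $\Z_pD$, then $\eps_g(te)=0$.
\end{lemma}

\begin{proof}
The cyclic group generated by $(g^{-1},t)$ has Sylow $p$-subgroup $D$. So $Xe$ is projective for this cyclic group, and the $p$-singular element $(g^{-1},t)$ has trace $0$ on $Xe$. This trace is also the trace of $x\mapsto g^{-1}xte$ on $X$. For $h\in G$, the coefficient of $h$ in $g^{-1}hte$ is the coefficient of $h^{-1}gh$ in $te$. Summing over $h$ gives $|C_G(g)|\,\eps_g(te)=0$.
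\end{proof}

The next lemma is well known, cf.\ \cite[Section 2]{Her}.

\begin{lemma}\label{LemKnown}
Let $t\in\V(\Z G)$ have finite order.
\begin{enumerate}
\item[(a)] If $t\ne1$, then $\eps_1(t)=0$.
\item[(b)] If some prime divides the order of $g\in G$ but not that of $t$, then $\eps_g(t)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the Berman--Higman theorem \cite[(1.4)]{Seh}. For (b) apply Lemma~\ref{LemTrace} at the given prime, with $U=\langle t\rangle$ and $e=1$. Here $1\neq D\leq G\times1$, so $X$ is free over $D$.
\end{proof}

\subsection{Facts from cohomology}

We write $\hH$ for Tate cohomology. For (C1) and (C2) see \cite[Chapters VI, VII]{Bro}, for (C3) see \cite[\S19]{CR}, and for (C4) see \cite[Appendix]{Ati}.

\begin{enumerate}
\item[(C1)] \emph{Periodicity.} Let $D$ be finite cyclic and $n\geq1$. The group $H^2(D,\Z)\cong\operatorname{Hom}(D,\mathbb{C}^\times)$ is generated by the class $\beta$ of any faithful linear character. The group $H^{2n}(D,\Z)$ is cyclic of order $|D|$, generated by $\beta^n$, and its generators are units of the ring $\hH^*(D,\Z)$. In particular, for any $D$-module $M$, cup product with $\beta^n$ maps $M^D$ onto $H^{2n}(D,M)$.

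\item[(C2)] \emph{Inflation.} If $M$ is a $(G\times U)$-module with $H^j(G,M)=0$ for all $j>0$, then inflation $H^i(U,M^G)\to H^i(G\times U,M)$ is an isomorphism for all $i\geq 0$.

\item[(C3)] \emph{Higman's criterion.} Let $X$ be a $\Z_pD$-lattice, $D$ finite, and let $D$ act on $M=\End_{\Z_p}(X)$ by conjugation. Then $\hH^0(D,M)$ is a finite ring, the quotient of $M^D=\End_{\Z_pD}(X)$ by the ideal of norms. If an idempotent of $M^D$ becomes $0$ in this ring, its image is a projective $\Z_pD$-module.

\item[(C4)] \emph{Chern classes.} A complex representation $W$ of $G$ has a total Chern class $c(W)=1+c_1(W)+c_2(W)+\cdots$ with $c_i(W)\in H^{2i}(G,\Z)$. It commutes with restriction and satisfies $c(W\oplus W')=c(W)c(W')$. For a linear character $\lambda$ it equals $1+\gamma$, where $\gamma\in H^2(G,\Z)$ is the class of $\lambda$.
\end{enumerate}

\section{Cohomology}

We compare two cohomology classes of $G\times U$, one coming from each factor. Their ``quotient'' is an endomorphism of $X$, and its Fitting decomposition gives the idempotent. The class from $G$ is the following.

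\begin{lemma}\label{LemClass}
There are $n\geq1$ and $\alpha\in H^{2n}(G,\Z)$ such that, for every cyclic $p$-subgroup $Q\neq1$ of $G$, the restriction of $\alpha$ generates $H^{2n}(Q,\Z)$.
\end{lemma}

\begin{proof}
We may assume that $s=|G|/p$ is an integer, as otherwise there is no such $Q$. Put $n=(p-1)s$ and $\alpha=c_n(\mathbb{C}G)$. Let $P$ be the subgroup of order $p$ of $Q$, and let $\gamma$ generate $H^2(P,\Z)$. The restriction of $\mathbb{C}G$ to $P$ contains each linear character $s$ times, so its total Chern class is $\prod_{i=1}^{p-1}(1+i\gamma)^s$. Hence $\alpha|_P=((p-1)!)^s\gamma^n\neq0$. As $p$ annihilates $H^{2n}(P,\Z)$, the class $\alpha|_Q$ is not a multiple of $p$. It therefore generates the cyclic $p$-group $H^{2n}(Q,\Z)$.
\end{proof}

\begin{proposition}\label{PropSplit}
Let $U$ be a finite cyclic group of units of $\Z_pG$ and let $X$ be as in Section~\ref{SecDouble}. There is an idempotent $e\in\Z_pG$ commuting with $U$ with the following property. Let $h\in G$ be a $p$-element, let $v\in U$ have order $p$, and put $D=\langle(h,v)\rangle$.
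\begin{enumerate}
\item[(a)] If $h=1$, then $Xe$ is projective over $\Z_pD$.
\item[(b)] If $h\neq1$, then $X(1-e)$ is projective over $\Z_pD$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M=\End_{\Z_p}(X)$ and $E=M^{G\times U}=\End_{\Z_p[G\times U]}(X)$. Take $\alpha$ and $n$ from Lemma~\ref{LemClass}, and let $\beta\in H^2(U,\Z)$ be the class of a faithful linear character. Inflate $\alpha$ and $\beta$ to $G\times U$.

Since $X$ is free over $\Z_pG$, so is $M\cong X^*\otimes X$. Thus $H^j(G,M)=0$ for $j>0$. By (C2), and by (C1) for the $U$-module $M^G$, every element of $H^{2n}(G\times U,M)$ is the cup product of $\beta^n$ with an element of $E$. So there is $f\in E$ with
\begin{equation}\label{EqKey}
\alpha\cup\mathrm{id}_X=\beta^n\cup f .
\end{equation}
In each finite ring $E/p^jE$ the sequence $(f^{k!})_{k\geq1}$ is eventually constant and idempotent. Hence it converges $p$-adically to an idempotent of $E$. This limit is the right multiplication by an idempotent $e\in\Z_pG$ commuting with $U$, and we denote it by $e$ as well.

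Now restrict \eqref{EqKey} to $D$ and read it in the ring $\hH^*(D,M)$. Write $\bar f$ and $\bar e$ for the images of $f$ and $e$ in the finite ring $\hH^0(D,M)$. This ring is annihilated by $|D|$, so $\bar e=\bar f^{\,k!}$ for all large $k$.

(a) Here $D\leq1\times U$. So $\alpha|_D=0$, while $\beta|_D$ is a unit by (C1). Then \eqref{EqKey} gives $\bar f=0$. Hence $\bar e=0$, and $Xe$ is projective by (C3).

(b) As $v$ has order $p$ and $h\neq1$, the projection $D\to\langle h\rangle$ is an isomorphism. So $\alpha|_D$ is a unit by Lemma~\ref{LemClass} and (C1). Then \eqref{EqKey} shows that $\bar f$ has a left inverse in the finite ring $\hH^0(D,M)$, so $\bar f$ is a unit. Hence $\bar e=1$, and $X(1-e)$ is projective by (C3).
\end{proof}

\section{Proofs of main results}

\begin{proof}[Proof of Theorem~\ref{ThSplit}]
Take $e$ from Proposition~\ref{PropSplit} for $U=\langle u\rangle$, and put $h=g_p^{-1}$ and $v=t_p$. Note that $v$ has order $p$. Apply Lemma~\ref{LemTrace} to $e$ if $g$ is $p$-regular, and to $1-e$ if $g$ is $p$-singular.
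\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThPQ}]
Let $u\in\V(\Z G)$ have order $pq$. Write $\rho_p(a)$ for the sum of the coefficients of $a$ at the $p$-regular elements of $G$, and define $\rho_q$ likewise. With $e$ as in Theorem~\ref{ThSplit}, every $p$-singular $t\in\langle u\rangle$ satisfies
\[
\rho_p(t)=\rho_p(t(1-e))=\eps(t(1-e))=1-\eps(e).
\]
The right-hand side does not depend on $t$, so $\rho_p(u)=\rho_p(u^q)$. Since $u^q$ has order $p$, Lemma~\ref{LemKnown} gives $\rho_p(u^q)=0$. Thus $\rho_p(u)=0$, and by symmetry $\rho_q(u)=0$.

Suppose that $G$ has no element of order $pq$. Then each $g\in G$ is $p$-regular or $q$-regular. If it is both, then $\eps_g(u)=0$ by Lemma~\ref{LemKnown}. Therefore
\[
1=\eps(u)=\rho_p(u)+\rho_q(u)=0,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThIneq}]
Fix an embedding of $\overline{\Q}$ in $\overline{\Q}_p$, extend characters linearly to $\Z_pG$, and put $\Psi=\sum_{i=1}^p(-1)^{i-1}\chi_i$. Let $\varphi_1,\dots,\varphi_{p-1}$ be the Brauer characters on the edges of the line, and put $\varphi_0=\varphi_p=0$. On $p$-regular elements $\chi_i=\varphi_{i-1}+\varphi_i$, so $\Psi=0$ there. By Brauer reciprocity $\chi_i+\chi_{i+1}$ is a projective character, so $\Psi=p\chi_1$ on $p$-singular elements. With $e$ from Theorem~\ref{ThSplit}, that theorem and Lemma~\ref{LemKnown}(b) now give
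\[
\Psi(u^j)=p\,\chi_1(u^je)\quad\text{if } p\nmid j,\qquad \Psi(u^j)=0\quad\text{if } p\mid j .
\]

Let $W$ be a $\overline{\Q}_pG$-module affording $\chi_1$. Then $\psi(t)=\chi_1(te)$ is the character of $\langle u\rangle$ on $eW$. Let $\nu(\eta)$ be the multiplicity of the eigenvalue $\eta$ of $u$ on $eW$, so that $0\leq\nu(\eta)\leq\mu(\eta,u,\chi_1)$. Since $e\in\Z_pG$, the values of $\psi$ and the root $\xi$ lie in an unramified extension of $\Q_p$. The primitive $p$-th roots of unity are Galois conjugate over this field, so $\nu(\xi\zeta^l)=\nu(\xi\zeta)$ for $1\leq l\leq p-1$. With $j$ running modulo $pm$, orthogonality gives
\begin{align*}
\sum_{i=1}^{p}(-1)^{i-1}\mu(\xi\zeta,u,\chi_i)
&=\frac1{pm}\sum_{j}\Psi(u^j)(\xi\zeta)^{-j}
=\frac1m\sum_{j}\psi(u^j)(\xi\zeta)^{-j}-\frac1m\sum_{p\mid j}\psi(u^j)\xi^{-j}\\
&=p\,\nu(\xi\zeta)-\sum_{l=0}^{p-1}\nu(\xi\zeta^l)
=\nu(\xi\zeta)-\nu(\xi)\;\geq\;-\mu(\xi,u,\chi_1).\qedhere
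\end{align*}
\end{proof}

\end{document}
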